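\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
{\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[Frames of marked points]{Frames of marked points, and unirationality of moduli spaces of pointed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli spaces of pointed curves $\M_{5,14}$, $\M_{7,13}$ and $\M_{8,12}$ are rational, and that $\M_{9,12}$ is unirational. This decides the unirationality of $\M_{g,n}$ for all $4\le g\le 9$ and all $n$, with the single exception of $\M_{8,13}$. The proofs rest on Mukai's descriptions of canonical curves and on explicit specializations.
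\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This text is concerned with the following classical question: ``How many points can one mark on a general curve of genus $g$, and still write down the curve and its points in terms of free parameters?'' In other words, one asks for which $n$ the moduli space $\M_{g,n}$ of smooth complex curves of genus $g$ with $n$ ordered points is unirational. Forgetting a point preserves unirationality, so the answer is a threshold depending on $g$.

The usual way to bound this threshold from below is interpolation. One finds a linear system of equations for the curves, chooses the points first, and then solves for the curve. This gives the exact threshold $n=15$ in genus $4$ and $6$, see \cite{Lo,CF,Fa}. In genus $5$, $7$, $8$ and $9$, a gap has remained between the spaces known to be unirational and those known to carry pluricanonical forms.

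\medskip
I close this gap in genus $5$, $7$ and $9$, and reduce it to one value of $n$ in genus $8$. Theorems \ref{thm:5}, \ref{thm:7} and \ref{thm:8} establish the \emph{rationality} of $\M_{5,14}$, $\M_{7,13}$ and $\M_{8,12}$. Theorem \ref{thm:9} establishes the unirationality of $\M_{9,12}$. The following table compares these results with earlier ones, whose sources are given in Section \ref{sec:related}.

\begin{center}
\begin{tabular}{l|c|c|c|c}
$g$ & 5 & 7 & 8 & 9\\ \hline
previously known to be unirational for $n\le$ & 12 & 11 & 11 & 9\\
proved here to be unirational for $n\le$ & \bf 14 & \bf 13 & \bf 12 & \bf 12\\
of non-negative Kodaira dimension for $n\ge$ & 15 & 14 & 14 & 13
\end{tabular}
\end{center}

\noindent I have not been able to decide whether $\M_{8,13}$ is unirational.

\medskip
The rest of the introduction describes the method, discusses earlier work, and fixes notation. Section \ref{sec:prelim} collects the tools. Each of Sections \ref{sec:5}--\ref{sec:9} then treats one genus, and they can be read independently. Genus $5$ shows the method in its simplest form, while genus $9$ requires the most work. All computations are done by hand and are written out. Section \ref{sec:conclusion} lists what is left open.

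\subsection{Frames of marked points and their relation to interpolation}

A general canonical curve of genus $5$, $7$, $8$ or $9$ is a linear section of a homogeneous variety. In genus $5$, this variety is $\PP^4$ embedded by quadrics. When $n$ is large enough the marked points span the linear space, so that a pointed curve is just a configuration of points satisfying some linear relations. Instead of choosing the points first, one can proceed as follows:
\begin{enumerate}
\item put a few marked points at coordinate points, where they absorb some of the equations;
\item regard the coefficients of the relations as unknowns, and solve for the remaining points one group of coordinates at a time, rather than one point at a time;
\item prove that the solutions obtained in this way come from general curves.
\end{enumerate}
In genus $5$ and $8$, all the equations met in step (2) are linear. In genus $9$ two quadratic equations survive, and they are solved after a unirational base change. Step (3) is needed because the variety of all solutions may be reducible. In genus $8$ and $9$, I carry it out by specializing to a configuration in which everything can be computed. In genus $7$ there is a shortcut, since the curves through $13$ general points turn out to be parametrized by a projective line.

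\subsection{Related works}\label{sec:related}

The systematic study of the birational type of $\M_{g,n}$ was started by Logan \cite{Lo}. He proved in particular the unirationality of $\M_{5,12}$ and $\M_{7,11}$. Casnati and Fontanari \cite{CF} showed that $\M_{5,n}$ is rational for $1\le n\le 12$, and together with Ballico \cite{BCF} that $\M_{8,11}$ is unirational. The last row of the table is due to Logan and Farkas \cite{Lo,Fa}; it is recorded in this form in the introduction of \cite{FV2}.

The closest earlier work is that of Farkas and Verra \cite{FV2}. They proved that $\M_{5,13}$, $\M_{7,13}$, $\M_{8,12}$ and $\M_{9,10}$ are uniruled, by showing that the canonical class is not pseudo-effective. The uniruledness of $\M_{5,14}$ is addressed in their preprint \cite{FV1}. This method does not provide parametrizations.

The idea of parametrizing pointed curves by points on Mukai's varieties \cite{Mu1,Mu2,Mu3} is well established. It directly gives the unirationality of $\M_{g,g}$ for $g=7,8,9$, see \cite{Ve,FV2}. The same varieties have been applied to pointed K3 surfaces in \cite{Ma}, and recently to spin curves in \cite{FV3} and to the stable rationality of $\M_g$ in \cite{SR}. For higher genus, I refer to \cite{KT}.

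Canonical curves through general points were studied by Stevens \cite{St}, and later by Larson and Vogt \cite{LV}. Checking an interpolation statement on a reducible curve, as in Lemma \ref{lem:lines}, is the standard technique of that subject. The base change to a multisection used in Section \ref{sec:9} goes back to Enriques.

\subsection{Conventions and notations}

\subsubsection{} Varieties are defined over $\C$ unless another field is specified. The space $\PP(V)$ parametrizes lines in $V$, and $\Gr(k,m)$ parametrizes $k$-dimensional subspaces of $\C^m$. Recall that $\M_{g,n}$ is irreducible of dimension $3g-3+n$.

\subsubsection{} Tuples of numbers or matrices are multiplied entry by entry. Orthogonality in $\C^m$ refers to the bilinear form $\sum x_iy_i$.

\subsubsection{} The space of $2\times2$ matrices is denoted by $\Mat_2$, and the subspace of symmetric ones by $\Sym_2$. The adjugate of $A\in\Mat_2$ is denoted by $A^*$. It depends linearly on $A$.

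\subsubsection{} The canonical class of a curve is denoted by $K$. For a pointed curve $(C,p_1,\dots,p_n)$, I write $\Gamma=p_1+\dots+p_n$.

\section{Linear sections and quadrics}\label{sec:prelim}

\subsection{Mukai's theorems}

\begin{thm}[{\cite{Mu2}}]\label{thm:mukai7}
Let $C\subset\PP^6$ be a general canonical curve of genus $7$, with normal bundle $N$. The space $W$ of quadrics containing $C$ has dimension $10$ and cuts out $C$. The kernel of the multiplication map $\Sym^2W\to H^0(\OO_{\PP^6}(4))$ is spanned by a tensor $\sigma_C$ of rank $10$, and the natural map $W\otimes\OO_C\to N^\vee(2)$ fits in an exact sequence
$$0\to N(-2)\to W\otimes\OO_C\to N^\vee(2)\to0.$$
\end{thm}

Denote by $S_8\subset\PP^{14}$ the Grassmannian $\Gr(2,6)$, and by $S_9\subset\PP^{13}$ the Grassmannian of Lagrangian subspaces of $\C^6$.

\begin{thm}[{\cite{Mu1,Mu3}}]\label{thm:mukai89}
Let $g=8$ or $9$. If $\Lambda$ is a general vector subspace of dimension $g$, then $S_g\cap\PP(\Lambda)$ is a general canonical curve of genus $g$. When $g=8$, the isomorphism class of this curve determines $\Lambda$ up to the action of $PGL_6$.
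\end{thm}

\subsection{Specialization}

Let $P$ be an irreducible variety parametrizing subspaces $\Lambda$ of dimension $g$, whose general member is everywhere transverse to $S_g$. Denote by $P^{(m)}$ the variety of tuples $(\Lambda,x_1,\dots,x_m)$ such that each $x_i$ is a point of $S_g\cap\PP(\Lambda)$ at which this intersection is transverse.

\begin{lemma}\label{lem:irr}
The variety $P^{(m)}$ is irreducible.
\end{lemma}
\begin{proof}
The projection $P^{(m)}\to P$ is smooth, so every irreducible component dominates $P$. Its general fiber is the $m$-th power of an irreducible curve.
\end{proof}

Thus an open condition on $P^{(m)}$ may be tested on any linear section, however degenerate it is away from the points $x_i$.

\subsection{Quadrics}

Here $\Bbbk$ is any field of characteristic $0$.

\begin{lemma}\label{lem:witt}
Let $Q$ be a quadratic form on $\Bbbk^{20}$ which is an orthogonal sum of ten hyperbolic planes, and let $Y\subset\Bbbk^{20}$ be a subspace of dimension $12$. Then $\{y\in Y\mid Q(y)=0\}$ is a geometrically irreducible and $\Bbbk$-rational hypersurface of $Y$.
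\end{lemma}
\begin{proof}
Let $N=Y\cap Y^\perp$ and $\nu=\dim N$. Since $\nu\le8$, the form $Q_{|Y}$ has rank at least $4$. By Witt's theorem, $N$ lies in a totally isotropic subspace $L$ of dimension $10$. Both $L$ and $Y$ are contained in $N^\perp$, where $Y$ has codimension $8-\nu$. Hence $\dim(L\cap Y)\ge\nu+2$. So the quadric has a smooth $\Bbbk$-point, and it is rational by projection from that point.
\end{proof}

\begin{defi}
Two quadratic forms $G$ and $G'$ span a \emph{good pencil} if, over $\overline\Bbbk$, the form $\lambda G+\mu G'$ has rank at least $3$ for all $(\lambda,\mu)\neq(0,0)$, and has rank at least $5$ for some $(\lambda,\mu)$.
\end{defi}

This is an open condition in families.

\begin{prop}\label{prop:two}
Suppose that $G$ and $G'$ span a good pencil on a $\Bbbk$-vector space $Y$. Then $X=\{G=G'=0\}\subset Y$ is geometrically integral of codimension $2$. If $X$ has a $\Bbbk$-point at which $dG$ and $dG'$ are independent, then $X$ is $\Bbbk$-unirational.
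\end{prop}
\begin{proof}
We may assume that $G$ has rank at least $5$, so that $\overline\Bbbk[Y]/(G)$ is factorial. The class of $G'$ in this ring is not a product of two linear forms, hence it is prime. This proves the first assertion.

Dividing $Y$ by the common kernel of $G$ and $G'$ and projectivizing, one gets a geometrically integral intersection of two quadrics in some $\PP^r$ with $r\ge4$. It is not a cone, and it has a smooth $\Bbbk$-point. Such a variety is $\Bbbk$-unirational by \cite[Proposition 2.3]{CTSS}.
\end{proof}

\section{Pointed curves of genus $5$}\label{sec:5}

Fix $n\in\{13,14\}$, and set $m=n-5$ and $k=n-12$. Let $(C,p_1,\dots,p_n)$ be a general pointed canonical curve in $\PP^4$. Choose coordinates $\xi_1,\dots,\xi_5$ in which $p_1,\dots,p_5$ are the coordinate points, and write
$$p_{5+i}=[x_{1,i}:\dots:x_{5,i}]\quad\text{with } x_{1,i}=1 .$$
This defines vectors $x_1=(1,\dots,1),x_2,\dots,x_5$ in $\C^m$, the last four up to scaling.

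Since $h^0(2K)=12\le n$, the quadrics through all the marked points are exactly those of the net defining $C$. In particular the marked points determine $C$. Moreover the ten products $x_ax_b$ with $a<b$ span a subspace of dimension $7$ of $\C^m$. Denote by $R\in\Gr(k,m)$ its orthogonal.

\begin{lemma}\label{lem:5}
The subspace $Rx_1+\dots+Rx_4\subset\C^m$ has dimension $4k$.
\end{lemma}
\begin{proof}
Forgetting $p_{14}$ replaces $R$ by the subspace of its elements whose last entry vanishes. So it is enough to treat $n=14$.

Set $\Delta=p_6+\dots+p_{14}$. The line bundle $A=\OO_C(\Gamma-K)$ is general of degree $6$, hence it is a non-special pencil without base points. Let $a_1,a_2$ be a basis of $H^0(A)$. For $b<c$, the product $a_j\xi_b\xi_c$ is a section of $K+\Delta$, so its residues add up to zero. No non-zero section of $A$ vanishes on $\Delta$. Hence taking residues along $\Delta$ identifies $H^0(A)$ with $R$.

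The forms $\xi_1,\dots,\xi_4$ span $H^0(K-p_5)$. So we have to prove that if $\eta_1,\eta_2\in H^0(K-p_5)$ and the section $a_1\eta_1+a_2\eta_2$ of $\OO_C(\Gamma)$ vanishes on $\Delta$, then $\eta_1=\eta_2=0$. This section also vanishes at $p_5$, and $h^0(p_1+\dots+p_4)=1$. It is therefore equal to $\lambda s_\Gamma$, where $\lambda\in\C$ and $s_\Gamma$ is the section with divisor $\Gamma$.

By the base point free pencil trick, the multiplication map
$$H^0(A)\otimes H^0(K)\to H^0(K+A)$$
has kernel $H^0(K-A)=0$. Both sides have dimension $10$, so it is an isomorphism. Since $\Gamma$ is a general member of $|K+A|$, we have $s_\Gamma=a_1\theta_1+a_2\theta_2$ for two differentials $\theta_1,\theta_2$ without a common zero. Both $\eta_j=\lambda\theta_j$ vanish at $p_5$, hence $\lambda=0$.
\end{proof}

\begin{thm}\label{thm:5}
The spaces $\M_{5,13}$ and $\M_{5,14}$ are rational.
\end{thm}
\begin{proof}
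Let $\TT$ be the variety of all tuples $(R,[x_2],\dots,[x_5])$ in $\Gr(k,m)\times(\PP^{m-1})^4$ which satisfy the conclusion of Lemma \ref{lem:5} and
$$x_a\perp Rx_1+\dots+Rx_{a-1}\qquad\text{for } a=2,\dots,5.$$
It is obtained from $\Gr(k,m)$ by successively taking open subsets and projectivized vector bundles. So it is irreducible and rational, of dimension
$$7k+\sum_{a=2}^5\bigl(m-1-(a-1)k\bigr)=n+12=\dim\M_{5,n}.$$
The above construction gives a generically injective rational map $\M_{5,n}\dashrightarrow\TT$, which is therefore birational.
\end{proof}

Together with \cite{CF} and \cite{Lo}, this gives the following.

\begin{cor}
For $n\ge1$, the space $\M_{5,n}$ is rational if and only if $n\le14$.
\end{cor}

\section{Pointed curves of genus $7$}\label{sec:7}

Given a set $\Gamma$ of $13$ points in $\PP^6$, denote by $I_\Gamma$ the space of quadrics containing it, and define
$$\Sigma_\Gamma=\ker\bigl(\Sym^2I_\Gamma\to H^0(\OO_{\PP^6}(4))\bigr).$$
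This space depends only on the points. It contains the tensor $\sigma_C$ of any curve $C\supset\Gamma$ to which Theorem \ref{thm:mukai7} applies.

\begin{prop}\label{prop:7}
If $\Gamma$ consists of $13$ general points on a general canonical curve $C$ of genus $7$, then $\dim\Sigma_\Gamma\le2$.
\end{prop}
\begin{proof}
The line bundle $L=\OO_C(2K-\Gamma)$ is general of degree $11$. By Noether's theorem, $U=I_\Gamma/W$ is equal to $H^0(L)$, which has dimension $5$. Consider the filtration
$$\Sym^2W\subset W\cdot I_\Gamma\subset\Sym^2I_\Gamma,$$
with graded pieces $\Sym^2W$, $W\otimes U$ and $\Sym^2U$. I bound the contribution of each piece to $\Sigma_\Gamma$.

The image of $\Sigma_\Gamma$ in $\Sym^2U$ lies in the kernel of $\Sym^2H^0(L)\to H^0(L^2)$. These spaces have dimensions $15$ and $16$, and the map has maximal rank for a general curve and a general non-special line bundle \cite{BE,JP}. Hence $\Sigma_\Gamma\subset W\cdot I_\Gamma$.

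Taking derivatives along $C$ in the normal directions, one sees that the image of $\Sigma_\Gamma$ in $W\otimes U$ lies in the kernel of
$$W\otimes H^0(L)\to H^0(N^\vee(2)\otimes L).$$
By Theorem \ref{thm:mukai7}, this kernel is $H^0(N(-2)\otimes L)=H^0(N(-\Gamma))$. The bundle $N$ has rank $5$ and degree $96$, so $\chi(N(-\Gamma))=1$. By \cite{St,LV}, it satisfies interpolation: for a general effective divisor $D$ of any degree, one of the two cohomology groups of $N(-D)$ vanishes. Hence $h^0(N(-\Gamma))=1$.

Finally $\Sigma_\Gamma\cap\Sym^2W=\C\sigma_C$ by Theorem \ref{thm:mukai7}.
\end{proof}

\begin{thm}\label{thm:7}
The space $\M_{7,13}$ is rational.
\end{thm}
\begin{proof}
Embed a general pointed curve canonically, with $p_1,\dots,p_8$ as the standard projective frame of $\PP^6$. Then $\Gamma$ becomes a point of $(\PP^6)^5$. Since $\sigma_C$ has rank $10$, the space $W$ is the smallest subspace of $I_\Gamma$ whose symmetric square contains $\sigma_C$. So the pair $(\Gamma,[\sigma_C])$ determines the pointed curve.

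By Proposition \ref{prop:7}, the point $[\sigma_C]$ lies in a projective space $\PP(\Sigma_\Gamma)$ of dimension at most $1$. On the other hand
$$\dim\M_{7,13}=31=\dim(\PP^6)^5+1.$$
It follows that $\M_{7,13}$ dominates $(\PP^6)^5$, that the spaces $\Sigma_\Gamma$ form a vector bundle of rank $2$ over a dense open subset, and that $\M_{7,13}$ is birational to its projectivization.
\end{proof}

\begin{cor}
The space $\M_{7,n}$ is unirational if and only if $n\le13$.
\end{cor}

\section{Pointed curves of genus $8$}\label{sec:8}

\subsection{Equations}

Fix $8\le n\le12$ and set $m=n-3$. For $A,B\in\Mat_2$, let $x(A,B)\in S_8$ be the row space of the $2\times6$ matrix $(I\,|\,A^*\,|\,B)$. Up to signs, its Pl\"ucker coordinates are
$$1,\quad\det A,\quad\det B,\quad\text{and the entries of } A,\ B,\ AB.$$
The coordinate points $o_1,o_2,o_3\in\PP^{14}$ corresponding to the first three coordinates lie on $S_8$. They are three planes whose sum is $\C^6$. Any general quadruple of planes is equivalent under $PGL_6$ to $(o_1,o_2,o_3,x(I,I))$. The stabilizer of this quadruple is $PGL_2$, acting on $(A,B)$ by simultaneous conjugation.

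Subspaces $\Lambda$ of dimension $8$ containing $o_1,o_2,o_3$ correspond, by projection from these points, to subspaces $\overline\Lambda\subset\Mat_2^3$ of dimension $5$. Denote by $P$ the Grassmannian parametrizing them. The point $x(A,B)$ lies in $\PP(\Lambda)$ if and only if $(A,B,AB)\in\overline\Lambda$. The intersection is transverse at this point if and only if the map
$$\Theta:\overline\Lambda\to\Mat_2,\qquad (A,B,D)\mapsto AB-D$$
is a submersion there.

Let $\TT$ be the variety of triples $(H,A,B)$, where $H\in\Gr(5,m)$ and $A,B\in\Mat_2^m=\C^m\otimes\Mat_2$, such that
$$A_1=B_1=I\qquad\text{and}\qquad A,\ B,\ AB\in H\otimes\Mat_2 .$$
Let $\TT^{c}\subset\TT$ be the open subset where the points $o_1,o_2,o_3$ and $x(A_i,B_i)$ are distinct and span a $\PP^7$ transverse to $S_8$. On this subset $H$ is determined by $A$ and $B$, so $\TT^c$ parametrizes linear sections of $S_8$ with $n$ marked points, the first four being prescribed. By Lemma \ref{lem:irr} and Theorem \ref{thm:mukai89}, the variety $\TT^c$ is irreducible and $\M_{8,n}$ is birational to $\TT^c/PGL_2$.

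Once $H$ and $A$ are given, the condition on $B$ is that its two columns lie in
$$E(H,A)=\{b\in H\otimes\C^2\mid Ab\in H\otimes\C^2\}$$
and take prescribed values at the index $1$. This space is defined by $2(m-5)$ linear equations in $10$ unknowns.

\subsection{Rationality}

\begin{lemma}\label{lem:lines}
At a general point of $\TT^c$, one has $\dim E(H,A)=20-2m$.
\end{lemma}
\begin{proof}
The vectors $\overline x_i=(A_i,B_i,A_iB_i)$ span $\overline\Lambda$, and evaluation at these vectors identifies the dual of $\overline\Lambda$ with $H$. So $E(H,A)$ is the space of pairs of linear maps $b,b':\overline\Lambda\to\C^2$ such that
\begin{equation}\label{eq:8}
A_i\,b(\overline x_i)=b'(\overline x_i)\qquad\text{for } i=1,\dots,m.
\end{equation}
We have to show that these $2m$ equations in $20$ unknowns are independent. This is an open condition on $P^{(m)}$, invariant under the stabilizer of $(o_1,o_2,o_3)$. By Lemma \ref{lem:irr}, it is enough to check it at one point of $P^{(9)}$.

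Let $\zeta$ be a primitive cube root of unity. For $j=0,1,2$, set $Y_j=\operatorname{diag}(\zeta^j,\zeta^{-j})$, choose a general $U_j\in\Mat_2$, and define
$$u_j=(U_j,0,U_jY_j),\qquad v_j=(Y_j,Y_j,Y_j^2).$$
The only linear relation among these six vectors is $v_0+v_1+v_2=0$. Let $\overline\Lambda$ be their span. The map $\Theta$ vanishes on the three lines $v_j+\C u_j$, and I take three general points on each of them.

At the point $v_j+su_j$, and for $l\ne j$, one has
$$d\Theta(u_l)=U_l(Y_j-Y_l),\qquad d\Theta(v_l)=sU_jY_l+2Y_jY_l-Y_l^2.$$
The two matrices $U_jY_l$ are independent. The two matrices $U_l(Y_j-Y_l)$ are general, since $Y_j-Y_l$ is invertible. Hence $d\Theta$ is onto for general $s$, and we have indeed defined a point of $P^{(9)}$.

Along each line, equation \eqref{eq:8} has degree at most $2$ in $s$. So it holds at three points if and only if
$$b(u_j)=0,\qquad b'(u_j)=U_jb(v_j),\qquad b'(v_j)=Y_jb(v_j).$$
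A solution is thus given by three vectors $b(v_j)\in\C^2$ such that $\sum b(v_j)=\sum Y_jb(v_j)=0$. These form a space of dimension $2=20-18$.
\end{proof}

\begin{thm}\label{thm:8}
The space $\M_{8,n}$ is rational for $8\le n\le12$.
\end{thm}
\begin{proof}
Let $\TT^\circ\subset\TT$ be the open subset where $\dim E(H,A)=20-2m$. Evaluation at the index $1$ maps $E(H,A)$ onto $\C^2$, because $B_1=I$. So the affine-linear system for $B$ has maximal rank on $\TT^\circ$, and $\TT^\circ$ is a bundle of affine spaces over an open subset of
$$\{(H,A)\mid A\in H\otimes\Mat_2,\ A_1=I\}.$$
Over a dense open subset of $\Gr(5,m)$, choose a basis $h_0,\dots,h_4$ of $H$ whose first entries are $1,0,0,0,0$. Then $A=h_0\otimes I+\sum_{j=1}^4h_j\otimes\alpha_j$ with arbitrary $\alpha_j\in\Mat_2$. In particular $\TT^\circ$ is irreducible. It meets $\TT^c$ by Lemma \ref{lem:lines}, so $\M_{8,n}$ is birational to $\TT^\circ/PGL_2$.

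Classically, a general pair $(\alpha_1,\alpha_2)$ has trivial stabilizer in $PGL_2$, and its orbit is described by the five independent traces of $\alpha_1,\alpha_2,\alpha_1^2,\alpha_1\alpha_2,\alpha_2^2$. Write $\alpha_3$, $\alpha_4$ and the $B_i$ in the basis $I,\alpha_1,\alpha_2,\alpha_1\alpha_2$ of $\Mat_2$. The resulting coordinates are invariant, and the equations for $B$ are affine-linear in them with invariant coefficients. Hence the function field of the quotient is a purely transcendental extension of that of $\Gr(5,m)$.
\end{proof}

\section{Pointed curves of genus $9$}\label{sec:9}

\subsection{Strategy}

\begin{thm}\label{thm:9}
The space $\M_{9,12}$ is unirational.
\end{thm}

\begin{cor}
The space $\M_{9,n}$ is unirational if and only if $n\le12$.
\end{cor}

Twelve general points on a canonical curve of genus $9$ satisfy three linear relations. In Section \ref{sec:eq9}, I put one of the points in special position and reduce these relations to two quadratic equations over a rational base. Section \ref{sec:ex9} treats in detail a configuration indexed by the eleventh roots of unity, on which the required open conditions are checked. Section \ref{sec:Z} constructs a unirational variety over which the two equations will acquire a solution. The pieces are assembled in Section \ref{sec:proof9}.

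\subsection{Equations}\label{sec:eq9}

Identify $\C^5$ with $\C\oplus\Sym_2\oplus\C$, and denote by $F$ its dual, with basis $q_0,\dots,q_4$. For $M\in\Sym_2$ and $y\in\C^2$, set
$$q(M)=(1,M_{11},M_{12},M_{22},\det M),\qquad \dot q(M,y)=(0,\,yy^T,\,y^TM^*y).$$
The second vector is the derivative of $q$ at $M$ in the direction $yy^T$. The points $[q(M)]$ are dense in the smooth quadric
$$\QQ=\{q_0q_4=q_1q_3-q_2^2\}\subset\PP^4.$$

A dense open subset of $S_9$ consists of the graphs of the symmetric matrices $\left(\begin{smallmatrix}M&y\\y^T&z\end{smallmatrix}\right)$. It is embedded in $\PP^{13}$ by the minors of all sizes, which I arrange as
$$\omega(M,y,z)=\bigl(q(M);\ y,\,M^*y;\ z\,q(M)-\dot q(M,y)\bigr)\in\C^5\oplus\C^4\oplus\C^5.$$
Letting $z$ go to infinity shows that $\omega_v=(0;0;v)$ defines a point of $S_9$ for every $[v]\in\QQ$. I write $\overline\omega(M,y)\in\C^9$ for the first nine coordinates of $\omega(M,y,z)$, and set
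$$\Pi(M)=\{(\lambda q(M);\,y,M^*y)\mid\lambda\in\C,\ y\in\C^2\}\subset\C^9 .$$

For $m\in\{10,11\}$, let $\mathcal B_m$ be the variety of pairs $(M,R)$ where
\begin{itemize}
\item $M=(M_1,\dots,M_m)\in\Sym_2^m$ is such that the vectors $q(M_i)$ span $\C^5$;
\item $R$ is a subspace of dimension $m-8$ of $\{r\in\C^m\mid\sum r_iq(M_i)=0\}$.
\end{itemize}
It is irreducible and rational, with $\dim\mathcal B_{10}=36$ and $\dim\mathcal B_{11}=42$. An element $\varphi$ of $R\otimes F$ is viewed as a tuple $(\varphi_1,\dots,\varphi_m)$ of linear forms on $\C^5$. Define
\begin{align*}
Y&=\Bigl\{y\in(\C^2)^m\ \Big|\ \sum r_iy_i=\sum r_iM_i^*y_i=0\text{ for all }r\in R\Bigr\},\\
\Phi&=\{\varphi\in R\otimes F\mid\varphi_i(q(M_i))=0\text{ for all } i\},\\
Q_\varphi(y)&=\sum_i\varphi_i\bigl(\dot q(M_i,y_i)\bigr).
\end{align*}
The quadratic forms $Q_\varphi$ with $\varphi\in\Phi$ are the components of a map $Q:Y\to\Phi^\vee$.

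Clearly $\dim Y\ge32-2m$. The $m$ equations defining $\Phi$ add up to zero, so $\dim\Phi\ge4m-39$.

\begin{defi}
The pair $(M,R)$ is \emph{regular} if both inequalities are equalities. That is, $(\dim Y,\dim\Phi)$ equals $(12,1)$ if $m=10$, and $(10,5)$ if $m=11$.
\end{defi}

Now let $m=11$. For $[v]\in\QQ$, set
$$\Phi_v=\{\varphi\in\Phi\mid\varphi_i(v)=0\text{ for all }i\}.$$
It is the kernel of a linear map $\Phi\to R$, so $\dim\Phi_v\ge2$. The equations to be solved are
\begin{equation}\label{eq:9}
\sum_i r_i\,\omega(M_i,y_i,z_i)\in\C\,\omega_v\qquad\text{for all } r\in R.
\end{equation}

\begin{lemma}\label{lem:solve}
Suppose that $\dim\Phi_v=2$, and let $y\in(\C^2)^{11}$. Then \eqref{eq:9} has a solution $z\in\C^{11}$ if and only if $y\in Y$ and $Q_\varphi(y)=0$ for all $\varphi\in\Phi_v$. In this case the solutions form an affine line.
\end{lemma}
\begin{proof}
The first nine coordinates of \eqref{eq:9} say that $y\in Y$. The last five say that
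$$\sum_iz_i\,\varphi_i(q(M_i))=Q_\varphi(y)\qquad\text{for all }\varphi\in R\otimes v^\perp,$$
where $v^\perp\subset F$ is the annihilator of $v$. These are $12$ equations in $11$ unknowns, and the space of relations among their left-hand sides is $\Phi_v$.
\end{proof}

\subsection{A cyclic configuration}\label{sec:ex9}

\begin{prop}\label{prop:ex}
There exist a regular pair $(M,R)\in\mathcal B_{11}$ and a point $[v]\in\QQ$ with the following properties.
\begin{enumerate}
\item[(a)] One has $\dim\Phi_v=2$, and the forms $Q_\varphi$ with $\varphi\in\Phi_v$ make up a good pencil on $Y$.
\item[(b)] The kernel of the map $\Phi\to F$, $\varphi\mapsto\varphi_{11}$, is spanned by one element $\varphi^0$. The form $Q_0=Q_{\varphi^0}$ has rank at least $3$ on $Y$.
\item[(c)] The map $Q:Y\to\Phi^\vee$ is a submersion at some zero of $Q_0$.
\item[(d)] There exist $y\in Y$ and $z\in\C^{11}$ such that:
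\begin{itemize}
\item $\sum r_i\,\omega(M_i,y_i,z_i)=0$ for all $r\in R$, and in particular $Q(y)=0$;
\item the vectors $\omega(M_i,y_i,z_i)$ span a space $\Lambda_0$ of dimension $8$, which does not contain $\omega_v$ and is transverse to $S_9$ at the eleventh point;
\item the vectors $\overline\omega(M_i,y_i)$ with $i\le10$ span $\C^9/\Pi(M_{11})$.
\end{itemize}
\end{enumerate}
\end{prop}
\begin{proof}
Index the points by the eleventh roots of unity $t$, the last point being $t=1$. This identifies $\C^{11}$ with $\C[t]/(t^{11}-1)$. Pairing with the vector $r^{\rho}=t^{-\rho}/11$ extracts the coefficient of $t^\rho$. Take
$$M=\begin{pmatrix}t&t^2\\t^2&2t^3\end{pmatrix},\qquad R=\langle r^5,r^7,r^{10}\rangle,\qquad v=(1,1,0,1,1).$$
Then $q(M)=(1,t,t^2,2t^3,t^4)$, so $(M,R)\in\mathcal B_{11}$.

\smallskip
\emph{Regularity.} Write $y=(y',y'')=\sum_j(\alpha_jt^j,\beta_jt^{j+1})$. Then
$$M^*y=\sum_j\bigl((2\alpha_j-\beta_j)t^{j+3},\,(\beta_j-\alpha_j)t^{j+2}\bigr).$$
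The forms $\alpha$, $\beta$, $\beta-\alpha$, $2\alpha-\beta$ are pairwise independent, and four consecutive residues modulo $11$ contain at most two of $5,7,10$. Hence the $12$ equations of $Y$ are independent.

The element $r^\rho\otimes q_l$ evaluates on $q(M)$ to a non-zero multiple of $t^{l-\rho}$, and $\rho-l$ takes the values $1,\dots,10$. Hence $\dim\Phi=5$.

The space $Y$ contains the six-dimensional subspace
$$y'=at+bt^3+ct^6+dt^8+et^9,\qquad y''=ft+bt^4+dt^9 .$$
The next table gives a basis of $\Phi$, together with the restriction of $Q_\varphi$ to this subspace. It is computed using $y^TM^*y=2t^3y'^2-2t^2y'y''+ty''^2$.
$$\begin{array}{l|l|l|l}
\varphi & Q_\varphi & \varphi(v) & 11\,\varphi_{11}\\ \hline
\varphi^1=r^7\otimes q_4-r^5\otimes q_2 & ab+4ce & r^7 & q_4-q_2\\
\varphi^2=2r^5\otimes q_1-r^7\otimes q_3 & d^2 & 2r^5-r^7 & 2q_1-q_3\\
\varphi^3=r^7\otimes q_2-r^5\otimes q_0 & b^2+cf+de & -r^5 & q_2-q_0\\
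\varphi^4=r^{10}\otimes q_4-r^7\otimes q_1 & 2ac+e^2 & r^{10}-r^7 & q_4-q_1\\
\varphi^5=r^{10}\otimes q_3-2r^7\otimes q_0 & 2df & r^{10}-2r^7 & q_3-2q_0
\end{array}$$
All the rank conditions in (a), (b) and (c) may be checked after restriction to this subspace.

\smallskip
\emph{Proof of (a).} By the third column, $\Phi_v$ has basis $\varphi^1+\varphi^2+2\varphi^3$ and $\varphi^1-\varphi^4+\varphi^5$. The corresponding forms are
\begin{align*}
G&=b(a+2b)+2c(f+2e)+d(d+2e),\\
G'&=a(b-2c)+e(4c-e)+2df,
\end{align*}
and both have rank $6$. If $\lambda\mu\neq0$, the restriction of $\lambda G+\mu G'$ to $a=b=d=0$ is $2\lambda cf+4(\lambda+\mu)ce-\mu e^2$, which has rank $3$.

\smallskip
\emph{Proof of (b).} The last column has rank $4$, and gives
$$\varphi^0=\varphi^2+\varphi^5-2(\varphi^1+\varphi^3-\varphi^4).$$
On $c=e=0$, the form $Q_0$ is $d(d+2f)-2b(a+b)$, which has rank $4$.

\smallskip
\emph{Proof of (c).} The Jacobian determinant of the second column with respect to $a,b,c,d,f$ is $\pm8d^2(2ab^2+acf-8bce)$. It does not vanish at $(a,b,c,d,e,f)=(1,1,0,1,0,\frac32)$, which is a zero of $Q_0$.

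\smallskip
\emph{Proof of (d).} Take
$$y'=t^3+t^6,\qquad y''=t^4-t,\qquad z=t^8-t^2.$$
Denote the coordinates of $\omega$ by $(q_0,\dots,q_4;\,y',y'',w',w'';\,g_0,\dots,g_4)$. Modulo $t^{11}-1$, one finds
\begin{gather*}
w'=t^3+t^6+2t^9,\qquad w''=-t^2-t^8,\\
g_0=t^8-t^2,\qquad g_1=-t-t^3-t^6-t^9,\qquad g_2=0,\\
g_3=2-t^2-t^8,\qquad g_4=-t-t^3-2t^4-t^6-3t^9 .
\end{gather*}
No coordinate involves $t^5$, $t^7$ or $t^{10}$, and the first nine coordinates already span the eight other monomials. So the relations hold and $\dim\Lambda_0=8$.

The six equations of $\Lambda_0$ are listed below. Next to them are their differentials along $S_9$ at the point $t=1$, where $M=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, $y=(2,0)$ and $z=0$. The local coordinates on $S_9$ are $q_1,q_2,q_3,y',y'',z$.
$$\begin{array}{l|l}
g_2 & dz-2dy''\\
g_0+w''+2q_2 & dz-dy'+dy''\\
g_3-w''-2q_0 & 2dz+dy'-dy''+2dq_2\\
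y''-q_4+q_1 & dy''-dq_1+2dq_2-dq_3\\
2g_1+y'+w'+2q_1 & 2dz-5dy'-dy''+2dq_1+2dq_3\\
2g_4-y'+3w'+2q_1+4q_4 & 2dz-11dy'+5dy''+10dq_1-8dq_2+2dq_3
\end{array}$$
Consider a common zero of these differentials, and let $s$ be its coordinate $dy''$. The first three rows give $dz=2s$, $dy'=3s$ and $dq_2=-3s$. The next two give $dq_1+dq_3=-5s$ and $dq_1+dq_3=6s$, so $s=0$. The last row then gives $dq_1=dq_3=0$. This proves transversality.

The second equation does not vanish on $\omega_v$. Finally, the eleven vectors $\overline\omega(M_i,y_i)$ span the hyperplane $y''-q_4+q_1=0$ of $\C^9$. This hyperplane does not contain $\Pi(M_{11})$, and the eleventh vector lies in $\Pi(M_{11})$. The last assertion follows.
\end{proof}

\subsection{A unirational quadric bundle}\label{sec:Z}

Over the open subset of $\mathcal B_{11}$ formed by the regular pairs satisfying (b), define
$$Z=\{(M,R,y)\mid y\in Y,\ Q_0(y)=0\}.$$
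All its fibers are irreducible quadrics, so $Z$ is irreducible of dimension $42+9=51$.

I first treat the analogous variety for ten points. For a regular pair in $\mathcal B_{10}$, denote again by $Q_0$ the form associated with a generator of $\Phi$.

\begin{lemma}\label{lem:Z10}
A general pair in $\mathcal B_{10}$ is regular. Over a dense open subset of $\mathcal B_{10}$, the variety $Z_{10}=\{(M,R,y)\mid y\in Y,\ Q_0(y)=0\}$ is irreducible and unirational, of dimension $47$.
\end{lemma}
\begin{proof}
Forgetting $M_{11}$ and replacing $R$ by $R_{10}=\{r\in R\mid r_{11}=0\}$ defines a dominant rational map $\mathcal B_{11}\dashrightarrow\mathcal B_{10}$. It sends a regular pair satisfying (b) to a regular pair. Indeed, the equations of the new space $Y$ are among the old ones, and the new space $\Phi$ is $\C\varphi^0$. This proves the first assertion.

Next I reparametrize $\mathcal B_{10}$. View elements of $F$ as functions on $\Sym_2$ by composing with $q$. For general $A,A'\in\Sym_2$, consider the two irreducible polynomials
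$$h(M)=\det(M-A),\qquad h'(M)=\det(M-A'),$$
which belong to $F$. The space $hF+h'F$ has dimension $9$, the only relation being $h\cdot h'=h'\cdot h$. Evaluation at ten general matrices $M_1,\dots,M_{10}$ identifies it with a hyperplane $s^\perp\subset\C^{10}$, where all entries of $s$ are non-zero. Then
$$R=\bigl\langle(s_ih(M_i))_i,\ (s_ih'(M_i))_i\bigr\rangle$$
defines a point of $\mathcal B_{10}$. Its space $\Phi$ is spanned by the single element
$$\varphi_i=s_i\bigl(h'(M_i)\,h-h(M_i)\,h'\bigr).$$
So $(M,R)$ determines the pencil spanned by $h$ and $h'$. The tangent hyperplanes to $\QQ$ in this pencil are exactly $h$ and $h'$, hence $(M,R)$ determines $\{A,A'\}$. The map $(A,A',M)\mapsto(M,R)$ is thus generically finite between varieties of dimension $36$, so it is dominant.

On $(\C^2)^{10}$, the form $Q_0$ is the orthogonal sum of ten binary forms, with matrices
$$s_i\bigl(h'(M_i)(M_i-A)^*-h(M_i)(M_i-A')^*\bigr).$$
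The $i$-th matrix is equal to
$$s_i\,h(M_i)h'(M_i)\,(M_i-A)^{-1}(A-A')(M_i-A')^{-1}.$$
Make the birational change of variables $N_i=(M_i-A)^{-1}+(A-A')^{-1}$. Since
$$\det N_i=\frac{h'(M_i)}{h(M_i)\det(A-A')},$$
the determinant of the $i$-th form is $\det N_i$ times a non-zero square. So all ten forms become hyperbolic over the field
$$\Bbbk=\C\bigl(A,A',N_1,\dots,N_{10},\sqrt{-\det N_1},\dots,\sqrt{-\det N_{10}}\bigr).$$
This field is purely transcendental over $\C$, because each quadric cone $\tau^2=-\det N_i$ is rational. By Lemma \ref{lem:witt}, the generic fiber of $Z_{10}\to\mathcal B_{10}$ is geometrically irreducible of dimension $11$, and becomes rational over $\Bbbk$.
\end{proof}

\begin{prop}\label{prop:Z}
The variety $Z$ is unirational.
\end{prop}
\begin{proof}
To a point $\bigl((M,R_{10},y),M_{11}\bigr)$ of $Z_{10}\times\Sym_2$, associate the space
$$\widetilde R=\Bigl\{r\in\C^{10}\ \Big|\ \sum_{i\le10}r_i\,\overline\omega(M_i,y_i)\in\Pi(M_{11})\Bigr\}.$$
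It contains $R_{10}$, and is defined by six linear equations. Let $\widetilde Z$ be the $\PP^1$-bundle with fiber $\PP(\widetilde R/R_{10})$ over the open subset where these equations are independent.

A general point of $Z$ lies over a general point of $\mathcal B_{10}$, so it gives a point of $Z_{10}\times\Sym_2$. The six equations are independent there, because they are so at the point of $Z$ given by Proposition \ref{prop:ex}(d). In particular $\widetilde Z$ is non-empty. By Lemma \ref{lem:Z10}, it is irreducible and unirational, of dimension $47+3+1=51$.

Choose $r\in R$ with $r_{11}=1$. Its first ten entries define a point of $\PP(\widetilde R/R_{10})$, so we get a rational map $Z\dashrightarrow\widetilde Z$. One recovers $r$ modulo $R_{10}$, as well as $y_{11}$, from the equality
$$\sum_{i\le10}r_i\,\overline\omega(M_i,y_i)=-\overline\omega(M_{11},y_{11}).$$
So this map is generically injective. Since $\dim Z=51$, it is birational.
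\end{proof}

\subsection{Proof of Theorem \ref{thm:9}}\label{sec:proof9}

Let $\TT$ be the variety of all tuples $(M,R,[v],y,z)$ satisfying \eqref{eq:9}, with $(M,R)\in\mathcal B_{11}$ and $[v]\in\QQ$. Let $\mathcal B^\circ\subset\mathcal B_{11}\times\QQ$ be the dense open subset where $(M,R)$ is regular and (a) holds, and let $\TT^\circ\subset\TT$ be its preimage.

\begin{lemma}\label{lem:T}
The variety $\TT^\circ$ is irreducible and unirational.
\end{lemma}
\begin{proof}
Let $\XX\to\mathcal B^\circ$ be the family with fibers
$$\{y\in Y\mid Q_\varphi(y)=0\text{ for all }\varphi\in\Phi_v\}.$$
It is locally defined by two equations in a vector bundle. By Proposition \ref{prop:two} all its fibers are irreducible of codimension $2$, so $\XX$ is irreducible. By Lemma \ref{lem:solve}, $\TT^\circ$ is a bundle of affine lines over $\XX$. It remains to prove that $\XX$ is unirational.

Let $(M,R,y)\in Z$. The map $\varphi\mapsto\varphi_{11}$ identifies $\Phi/\C\varphi^0$ with the annihilator of $q(M_{11})$ in $F$. Since $Q_0(y)=0$, there is a unique $\overline v\in\C^5/\C q(M_{11})$ such that
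\begin{equation}\label{eq:v}
Q_\varphi(y)=\varphi_{11}(\overline v)\qquad\text{for all }\varphi\in\Phi.
\end{equation}
By Proposition \ref{prop:ex}(c), the map $Q$ is a submersion at a general point of $Z$. Hence $(M,R,y)\mapsto(M,R,\overline v)$ is dominant.

The projection of $\QQ$ from its point $[q(M_{11})]$ is birational onto $\PP(\C^5/\C q(M_{11}))$. Denoting by $[v]\in\QQ$ the point lying over $[\overline v]$, we obtain a dominant rational map $Z\dashrightarrow\mathcal B^\circ$. By \eqref{eq:v}, one has $Q_\varphi(y)=0$ for all $\varphi\in\Phi_v$. The differentials of these forms are independent at $y$, again because $Q$ is a submersion there.

So the generic fiber of $\XX\to\mathcal B^\circ$ acquires a smooth point over the function field of $Z$. It is unirational over this field by Proposition \ref{prop:two}, and the lemma follows from Proposition \ref{prop:Z}.
\end{proof}

\begin{lemma}\label{lem:dom}
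There is a dominant rational map $\TT^\circ\dashrightarrow\M_{9,12}$.
\end{lemma}
\begin{proof}
At any point of $\TT$, the twelve vectors $\omega(M_i,y_i,z_i)$ and $\omega_v$ span a space $\Lambda$ of dimension at most $9$. For $i=1,\dots,11$, let $\TT_i\subset\TT$ be the open subset where $\dim\Lambda=9$ and $\Lambda$ is transverse to $S_9$ at the $i$-th point.

By Proposition \ref{prop:ex}(a) and (d), the variety $\TT^\circ$ meets $\TT_{11}$. It is invariant under permutations of the indices, so it meets every $\TT_i$. Being irreducible, it meets $\TT^c=\bigcap_i\TT_i$.

Let $P$ be the variety of pairs $([v],\Lambda)$ with $[v]\in\QQ$, $\dim\Lambda=9$ and $\omega_v\in\Lambda$. It is irreducible. Since $S_9$ is homogeneous, Theorem \ref{thm:mukai89} shows that a general member of $P$ cuts out a general curve of genus $9$ with a general marked point. Hence $P^{(11)}$ dominates $\M_{9,12}$.

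On $\TT^c$, the space $R$ consists of all relations modulo $\omega_v$ among the first eleven vectors, so it is determined by the points. This identifies $\TT^c$ with an open subset of $P^{(11)}$, which is irreducible by Lemma \ref{lem:irr}. The non-empty open subset $\TT^\circ\cap\TT^c$ is therefore dense in both $\TT^\circ$ and $P^{(11)}$.
\end{proof}

Theorem \ref{thm:9} is the combination of Lemmas \ref{lem:T} and \ref{lem:dom}. \qed

\section{Concluding remarks}\label{sec:conclusion}

\subsection{The space $\M_{8,13}$}

This is now the only space $\M_{g,n}$ with $4\le g\le9$ whose unirationality is undecided. It corresponds to $m=10$ in Section \ref{sec:8}. The space $E(H,A)$ is then defined by ten equations in ten unknowns, while it must contain the two columns of $B$. So $(H,A)$ has to lie in a determinantal locus of expected codimension $4$, which I do not know how to parametrize.

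\subsection{Rationality in genus $9$}

The proof of Theorem \ref{thm:9} involves two base changes, and says nothing about the rationality of $\M_{9,12}$. A first question in this direction is whether the fibration $\XX\to\mathcal B^\circ$ has a rational section through its smooth locus.

\end{document}
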